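\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\capa}{cap}

\title[The collapse point of interacting trails]{Interacting self-avoiding trails: exact location of the collapse transition in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A self-avoiding trail is a lattice path that uses no edge twice. Rewarding its repeated visits to a site gives a standard undirected model of a polymer in a poor solvent. Simulations suggest that this polymer collapses exactly at the weights produced by a kinetic growth rule, and that in three dimensions the transition there is of first order.

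We prove that, on $\Z^d$ with $d$ large, the transition has this location and this order. Normalize the inverse temperature so that the kinetic weights correspond to $\beta=1$. The free energy exists, equals $\log(2d-1)$ at $\beta=1$, and has a corner there, with latent heat $1+O(1/d)$. For every $\beta<1$, all but a fraction $O(d^{-2})$ of the monomers are alone at their site. For every $\beta>1$, all but a fraction $O(d^{-1})$ of them sit at sites whose $2d$ edges are all occupied. The kinetic point is also multicritical: the free energy has a corner in every non-trivial direction of the space of on-site interactions. In any dimension $d\ge3$, we reduce the first order transition to the existence of two infinite trajectories through one site in the Lorentz mirror model.
\end{abstract}
\maketitle

\section{Introduction}

The collapse of a polymer in a poor solvent is well understood for the interacting partially directed self-avoiding walk (IPDSAW). Nguyen and P\'etr\'elis \cite{NP} expressed its partition function through an auxiliary random walk, and the collapse point is the temperature at which the weights become a probability law. The three regimes were then described by Carmona, Nguyen and P\'etr\'elis \cite{CNP} and by Carmona and P\'etr\'elis \cite{CP}.

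Directedness is imposed to make the model tractable, and much less is known without it. Ueltschi \cite{U} and Hammond and Helmuth \cite{HH} treat weak attraction, far from the transition. P\'etr\'elis and Torri \cite{PT} prove a collapse transition for prudent walks.

The aim of this paper is to locate the transition, and to find its order, for a nearest-neighbour polymer whose only constraint is excluded volume. As for the IPDSAW, the collapse point is the one at which the weights become a probability law. The reason is different, since neither phase has an explicit free energy. We show instead that at this point a single chain can adopt a whole interval of densities at no exponential cost.

\subsection{Model}
A \emph{trail} of length $n$ is a nearest-neighbour path $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\Z^d$ whose $n$ unoriented edges are distinct. It is \emph{closed} if $\gamma_n=\gamma_0$. Let $\Omega_n$ be the set of trails of length $n$ with $\gamma_0=0$. We call $1,\dots,n-1$ the \emph{monomers} of $\gamma$, and we let
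\[
k_v(\gamma)=\#\{1\le i\le n-1:\gamma_i=v\}\in\{0,\dots,d\}
\]
be the number of passages of $\gamma$ through $v$. Each passage uses a pair of edges at $v$.

A \emph{potential} is a function $J:\{0,\dots,d\}\to\R$ with $J(0)=0$. The interacting self-avoiding trail with potential $J$ is defined by
\begin{equation}\label{model}
H_J(\gamma)=\sum_{v\in\Z^d}J(k_v(\gamma)),\qquad
Z_n(J)=\sum_{\gamma\in\Omega_n}\ee^{H_J(\gamma)},\qquad
P_{n,J}(\gamma)=\frac{\ee^{H_J(\gamma)}}{Z_n(J)}.
\end{equation}
Adding a linear function $k\mapsto ck$ to $J$ does not change $P_{n,J}$. We show in Section \ref{sec:exist} that for $d\ge3$ the free energy
\[
F(J)=\lim_{n\to\infty}\tfrac1n\log Z_n(J)
\]
exists and is a finite convex function of $J$.

The \emph{kinetic potential} is
\begin{equation}\label{defh}
h(k)=\sum_{j=0}^{k-1}\log\frac{2d-1}{2d-1-2j}.
\end{equation}
It is non-decreasing and strictly convex, with $h(0)=h(1)=0$, so it is attractive. The polymer at inverse temperature $\beta$ is $P_{n,\beta h}$, and we write $f(\beta)=F(\beta h)$. For $d=2$ this is the usual interacting trail, with weight $3^\beta$ per doubly visited site \cite{OP}. For $d=3$ the weights of doubly and triply visited sites are $(5/3)^\beta$ and $(25/3)^\beta$, one of the families simulated in \cite{BOP}. We set $\bar h=h(d)/d$. Convexity and Stirling's formula give
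\begin{equation}\label{hbar}
0\le H_h(\gamma)\le \bar h\, n\quad(\gamma\in\Omega_n),\qquad \bar h=1+O(1/d).
\end{equation}

\subsection{Mirror representation}\label{sec:mirror}
At each site of $\Z^d$, independently, choose uniformly a partition of the $2d$ incident edges into $d$ pairs. This partition is called a \emph{mirror}, and the resulting model is the Lorentz mirror model at full density. Linking the paired edges decomposes the edge set of $\Z^d$ into \emph{trajectories}, which are closed or doubly infinite trails.

Let $X=(X_i)_{i\ge0}$ start at $0$ along a uniformly chosen edge and follow its trajectory. Let $L\le\infty$ be the length of this trajectory, write $\bP$ for the underlying law, and put $\theta=\bP(L=\infty)$. A uniform mirror contains $k$ prescribed disjoint pairs with probability
\begin{equation}\label{pairs}
\prod_{j=0}^{k-1}(2d-1-2j)^{-1}=(2d-1)^{-k}\ee^{h(k)}.
\end{equation}
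Hence, with $X[s,t]=(X_s,\dots,X_t)$, we have for $\gamma\in\Omega_n$
\begin{equation}\label{rep}
w(\gamma):=\bP(X[0,n]=\gamma)=\frac{\ee^{H_h(\gamma)}}{2d(2d-1)^{n-1}},
\qquad Z_n(h)=2d(2d-1)^{n-1}\,\bP(L\ge n).
\end{equation}
This correspondence between growing trails and interacting trails is classical \cite{B,OP,PO}. It does not by itself say that anything happens at $\beta=1$.

\section{Main results}

Throughout the paper, $C$ and $d_0$ denote finite constants that depend on nothing, not even on $d$. The value of $C$ may change from line to line.

\subsection{Location and order of the transition}

\begin{theorem}[Collapse transition]\label{thA}
For $d\ge d_0$ we have $f(1)=\log(2d-1)$ and
\[
0\le f'(1-)\le Cd^{-3},\qquad \bar h-Cd^{-2}\le f'(1+)\le\bar h .
\]
In particular, there is a first order transition at $\beta_c=1$.
\end{theorem}

By convexity and \eqref{hbar}, the slope of $f$ varies by $O(d^{-2})$ in total away from $\beta_c$. The next result describes the path in the three regimes. A monomer $i$ is \emph{isolated} if $k_{\gamma_i}(\gamma)=1$. It is \emph{saturated} if $k_{\gamma_i}(\gamma)=d$, in which case the polymer occupies every edge at $\gamma_i$.

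\begin{theorem}[Coil and globule]\label{thB}
Let $d\ge d_0$ and sample $\gamma$ from $P_{n,\beta h}$.
\begin{enumerate}
\item If $\beta<1$, then at most $Cd^{-2}n$ monomers are not isolated, except with probability exponentially small in $n$.
\item If $\beta=1$, then the mean number of monomers that are not isolated is at most $Cd^{-2}n$. Moreover $1-\theta\le Cd^{-3}$ and
\[
Z_n(h)=2d(2d-1)^{n-1}\big(\theta+O(n^{-149})\big).
\]
\item If $\beta>1$, then at most $Cd^{-1}n$ monomers are not saturated, except with probability exponentially small in $n$.
\end{enumerate}
\end{theorem}

\subsection{Multicriticality}
The singularity does not depend on the line along which one crosses $h$. Also, arbitrarily small perturbations of $h$ select any local density $k/d$, up to an error $O(d^{-1/2})$.

\begin{theorem}[The kinetic point is multicritical]\label{thC}
Let $d\ge d_0$.
\begin{enumerate}
\item For every potential $g$ that is not linear, $t\mapsto F(h+tg)$ is not differentiable at $0$.
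\item Let $j\in\{1,\dots,d\}$ and $g_j(k)=-k(k-j)^2$. For every $t>0$, under $P_{n,h+tg_j}$,
\[
\frac1n\sum_{i=1}^{n-1}\Big(\frac{k_{\gamma_i}(\gamma)}{d}-\frac jd\Big)^2\le \frac Cd
\]
except with probability exponentially small in $n$.
\end{enumerate}
\end{theorem}

All three theorems come from one inequality, valid in every dimension $d\ge3$. Let $N$ be the number of distinct infinite trajectories through the origin, and let $m_1,\dots,m_N$ be their numbers of passages there. For $\lambda\in[0,1]$, keep each of these trajectories independently with probability $\lambda$, and let $K_\lambda$ be the total number of passages of those kept. Then $\bE[K_\lambda]=\lambda d\theta$. If $\theta>0$ we define, for any potential $g$,
\begin{equation}\label{defE}
\cE_g(\lambda)=\frac{\bE[g(K_\lambda)]}{\lambda d\theta}.
\end{equation}
This is the $g$-energy per monomer of the kept trajectories. Since $g(0)=0$, it is a polynomial in $\lambda$, and so it is defined at $\lambda=0$ as well.

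\begin{theorem}[Variational lower bound]\label{thD}
Let $d\ge3$ and assume $\theta>0$. Then $F(h)=\log(2d-1)$, and for every potential $g$,
\begin{equation}\label{cone}
F(h+g)\ge F(h)+\max_{0\le\lambda\le1}\cE_g(\lambda).
\end{equation}
If moreover $\bP(N\ge2)>0$, then $f$ is not differentiable at $\beta=1$.
\end{theorem}

\subsection{Discussion and open problems}
The identification of the kinetic point with the collapse point of trails was proposed in the physics literature, see \cite{B,OP,PO}. On $\Z^3$, Bedini, Owczarek and Prellberg \cite{BOP} found numerically that the family $\beta h$ has a first order transition at $\beta=1$, at the place where a line of first order transitions meets a line of second order ones. On the triangular lattice, Doukas, Owczarek and Prellberg \cite{DOP} found that the swollen, globular and maximally dense phases meet at the kinetic point. Nahum, Serna, Somoza and Ortu\~no \cite{NSSO} explained the special nature of this point by an enlarged symmetry of the associated field theory. Theorems \ref{thA}--\ref{thC} are rigorous counterparts of these predictions in high dimension. We know of no earlier rigorous determination of a collapse point for a self-avoiding polymer on $\Z^d$ that is neither directed nor prudent.

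To apply Theorem \ref{thD} we need information on the mirror model at infinite times. Elboim, Gloria and Hern\'andez \cite{EGH} control it for $d\ge4$ and small mirror density, up to a long but finite time. Elboim and Sly \cite{ES} reach infinite times for the interchange process in $d\ge5$. Neither result covers our setting, so Section \ref{sec:ret} proves the estimates that we use. They serve here as a tool for the polymer problem.

The results have limits that should be kept in mind. They concern trails, not site-avoiding walks. The constant $d_0$ given by the proof is very large. The words coil and globule refer to the local density, as in Theorem \ref{thB}, and we do not determine the diameter of the polymer.

\subsubsection*{Open problems}
\begin{itemize}
\item Show that the diameter is of order $n^{1/2}$ for all $\beta<1$ and $n^{1/d}$ for all $\beta>1$.
\item Decide whether $f'(1-)=\cE_h(0)$ and $f'(1+)=\cE_h(1)$.
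\item Prove that $f$ is singular at $\beta=1$ on $\Z^3$ and on $\Z^2$.
\end{itemize}

\section{Preparation}\label{sec:prep}
In this section and the next, $d\ge3$ is fixed, and $C_*$ denotes constants that may depend on $d$ and on the potentials.

\subsection{Basic properties of the mirror walk}\label{sec:basic}
For an oriented edge $e$, let $Te$ be the edge paired with $e$ at its head, oriented away from that site. The map $T$ is a bijection. Let $X^e$ be the walk that traverses $e,Te,T^2e,\dots$, with $X^e_0$ the tail of $e$. Reversal of edges conjugates $T$ to $T^{-1}$, and no edge is paired with itself. So an orbit never contains both orientations of an edge, and $X[0,n]$ is a trail if and only if $L\ge n$. Let $\cF_t=\sigma(X_0,\dots,X_t)$. We use three facts.

\smallskip\noindent
(M1) \emph{Transitions.} Suppose $X[0,t]$ is a trail, $t\ge1$, with $j$ earlier passages through $X_t$. Given $\cF_t$, each unused edge at $X_t$ is taken next with probability $1/(2d-1-2j)$.

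\smallskip\noindent
(M2) \emph{Stationarity.} For each $s\ge0$, the pair $((X_{s+i}-X_s)_{i\ge0},L)$ has the law of $(X,L)$. Indeed, let $\Phi(e)\ge0$ be a translation invariant function of $e$ and of the mirrors. Then
\[
\sum_{e\text{ leaving }0}\ \sum_{e'}\bE\big[\mathbf 1_{Te=e'}\Phi(e')\big]
=\sum_{e'\text{ leaving }0}\ \sum_{e}\bE\big[\mathbf 1_{Te=e'}\Phi(e')\big]
=\sum_{e'\text{ leaving }0}\bE[\Phi(e')].
\]

\noindent
(M3) \emph{Restart at a new site.} Fix $\gamma\in\Omega_t$ with $\gamma_t\notin\{\gamma_0,\dots,\gamma_{t-1}\}$, and let $A$ be its set of sites. Given $X[0,t]=\gamma$, the mirror at $\gamma_t$ and those outside $A$ are still independent and uniform. So the next edge $e$ is uniform among $2d-1$ choices, and until it returns to $A$ the walk then has the unconditioned law of $X^e$.

\subsection{Splicing}
Following Catlin \cite{Ca}, a finite graph is \emph{collapsible} if every vertex set of even size is the set of odd-degree vertices of some connected spanning subgraph. A \emph{junction} is a set $U=W+\{0,1\}^d$, where $W\subset\Z^d$ is finite, non-empty and connected. An edge is \emph{internal} if both its ends are in $U$. The following lemma is proved in the Appendix.

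\begin{lemma}\label{coll}
A junction, with its internal edges, is a collapsible graph.
\end{lemma}

\begin{lemma}\label{splice}
Let $U$ be a junction. Consider finitely many edge-disjoint trails, called strands, that have no internal edge and no passage through $U$. Assume that all their endpoints lie in $U$, with at most two exceptions, belonging to different strands. Then the strands and some internal edges can be assembled into one trail, whose passages outside $U$ are exactly those of the strands. If there is no exception, this trail is closed and may start at any site of $U$.
\end{lemma}

\begin{proof}
Replace each strand by a single edge between its endpoints, and treat each exceptional endpoint as a new vertex of degree one. By Lemma \ref{coll}, we can add a connected spanning subgraph of $U$ so that all sites of $U$ have even degree, apart from one site if there is exactly one exception. The resulting multigraph is connected and has at most two odd vertices, and it has none if there is no exception. Take an Euler trail of it and put the strands back.
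\end{proof}

\subsection{Existence of the free energy}\label{sec:exist}

\begin{proposition}\label{exist}
For every potential $J$, the limit $F(J)$ exists. It is finite and convex in $J$.
\end{proposition}

\begin{proof}
Write $Z_n=Z_n(J)$. Clearly $|\log Z_n|\le C_*n$, and deleting the last step gives $Z_{n+1}\le C_*Z_n$. A trail that is not closed has an unused edge at its last site, by parity. A closed trail has one too, once it is restarted from its lexicographically largest site. Therefore
\begin{equation}\label{ratio}
(C_*n)^{-1}Z_n\le Z_{n+1}\le C_*Z_n .
\end{equation}

Let $\gamma\in\Omega_n$, $\gamma'\in\Omega_m$, $s=n+m$ and $R=\lceil(s+1)^{2/d}\rceil$. At most $(s+1)^2$ translates of $\gamma'$ meet $\gamma$. So there is $x\in[-R,R]^d$ such that $\gamma'$, translated to start at $\gamma_n+x$, has no site in common with $\gamma$. Let $W$ be a shortest path from $\gamma_n$ to $\gamma_n+x$, chosen by a fixed translation invariant rule, and let $U=W+\{0,1\}^d$. Then $|U|\le C_*R$.

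Delete the internal edges of both trails, cut what remains at the sites of $U$, and apply Lemma \ref{splice}. We get a trail $\gamma''$ whose length is within $C_*R$ of $s$, and
\[
H_J(\gamma'')\ge H_J(\gamma)+H_J(\gamma')-C_*R .
\]
To recover $(\gamma,\gamma')$ from $\gamma''$, known up to translation, it is enough to specify $x$, the position of $U$, the first edges of the two trails, and the pairs of edges that they use at each site of $U$. There are at most $s^{C_*}\ee^{C_*R}$ possibilities. With \eqref{ratio} and $2/d\le2/3$, this gives
\[
\log Z_{n+m}\ge\log Z_n+\log Z_m-C_*(n+m)^{3/4}.
\]
A theorem of de Bruijn and Erd\H os \cite{dBE} states that $a_n/n$ has a limit whenever $a_{n+m}\ge a_n+a_m-\psi(n+m)$ with $\psi\ge0$ non-decreasing and $\sum\psi(n)/n^2<\infty$. So $F(J)$ exists. It is a limit of convex functions.
\end{proof}

\section{The variational lower bound: proof of Theorem \ref{thD}}
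The identity $F(h)=\log(2d-1)$ follows from \eqref{rep} and $\theta\le\bP(L\ge n)\le1$. To prove \eqref{cone}, we thin out the trajectories that cross a large box and splice those kept into a single trail. The splicing has a cost of surface order only. Fix $g$, $\lambda\in(0,1]$ and
\begin{equation}\label{phi}
\varphi>F(h+g)-\log(2d-1).
\end{equation}
The constants $C_*$ may now depend on $\varphi$.

\subsubsection*{Step 1: a random family of strands}
Let $\Lambda=[-R,R]^d\cap\Z^d$ and $U=([-R-2,R+2]^d\cap\Z^d)\setminus\Lambda$. Then $U$ is a junction, obtained by taking for $W$ the boundary of the box $[-R-2,R+1]^d$.

From each edge entering $\Lambda$, follow the mirrors until the first exit from $\Lambda$. Up to orientation, this yields edge-disjoint strands, with endpoints in $U$ and all passages in $\Lambda$. Keep each of them independently with probability $\lambda$, and call $\Gamma$ the family kept. Let $k_v(\Gamma)$ be its number of passages through $v$, let $|\Gamma|=\sum_{v\in\Lambda}k_v(\Gamma)$, and define $H_J(\Gamma)$ as in \eqref{model}.

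If $\Gamma=\Gamma_0$, then the mirrors contain all the pairs used by $\Gamma_0$. By \eqref{pairs},
\begin{equation}\label{PG}
\bP(\Gamma=\Gamma_0)\le(2d-1)^{-|\Gamma_0|}\ee^{H_h(\Gamma_0)}.
\end{equation}

\subsubsection*{Step 2: comparison with one polymer}
Lemma \ref{splice} turns each possible $\Gamma_0$ into a closed trail $\gamma$ that starts at a fixed corner of $U$. The map $\Gamma_0\mapsto\gamma$ is injective, because the passages of $\gamma$ in $\Lambda$ determine $\Gamma_0$. The length of $\gamma$ differs from $|\Gamma_0|$, and $H_{h+g}(\gamma)$ differs from $H_{h+g}(\Gamma_0)$, by at most $C_*R^{d-1}$. So \eqref{PG} gives
\[
\bE\big[\ee^{H_g(\Gamma)-\varphi|\Gamma|}\big]\le \ee^{C_*R^{d-1}}\sum_{n\ge1}Z_n(h+g)\,(2d-1)^{-n}\ee^{-\varphi n}.
\]
The series converges by \eqref{phi}. By Jensen's inequality,
\begin{equation}\label{jensen}
\sum_{v\in\Lambda}\bE\big[g(k_v(\Gamma))-\varphi\,k_v(\Gamma)\big]\le C_*R^{d-1}.
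\end{equation}

\subsubsection*{Step 3: the infinite volume limit}
Consider the closed trajectories through a site $v$, together with the arcs that join two passages through $v$ of the same infinite trajectory. They lie in a ball around $v$, whose radius is finite and has a law that does not depend on $v$. Suppose that this ball lies in $\Lambda$. Then a pair at $v$ belongs to a strand exactly when its trajectory is infinite, and two such pairs belong to the same strand exactly when they belong to the same trajectory.

Hence the law of $k_v(\Gamma)$ converges to that of $K_\lambda$, uniformly as the distance from $v$ to $\Lambda^c$ tends to infinity. Dividing \eqref{jensen} by $|\Lambda|$ and letting $R\to\infty$, we get $\bE[g(K_\lambda)]\le\varphi\lambda d\theta$, that is, $\cE_g(\lambda)\le\varphi$. This holds for every $\varphi$ as in \eqref{phi}, and it extends to $\lambda=0$ by continuity. This proves \eqref{cone}.

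\subsubsection*{Step 4: the corner}
Since $\cE_{tg}=t\cE_g$, the convex function $t\mapsto F(h+tg)$ satisfies
\begin{equation}\label{der}
\partial_t^-F(h+tg)\big|_{t=0}\le\min_\lambda\cE_g(\lambda),\qquad
\partial_t^+F(h+tg)\big|_{t=0}\ge\max_\lambda\cE_g(\lambda).
\end{equation}
For $g=h$, the definition \eqref{defE} gives
\begin{equation}\label{E01}
\cE_h(0)=\frac1{d\theta}\,\bE\Big[\sum_{i\le N}h(m_i)\Big],\qquad
\cE_h(1)=\frac1{d\theta}\,\bE\Big[h\Big(\sum_{i\le N}m_i\Big)\Big].
\end{equation}
The function $h$ is strictly convex with $h(0)=0$, so it is strictly superadditive. Thus $\cE_h(1)>\cE_h(0)$ when $\bP(N\ge2)>0$. \qed

\section{Return estimates for the mirror walk}\label{sec:ret}
From now on $d$ is large. Set
\[
q(n)=\max_{y\in\Z^d}\bP(X_n=y,\ L\ge n),\qquad r(n)=\bP(X_n=0,\ L\ge n).
\]
Note that $\bP(L=n)\le r(n)\le q(n)$.

\begin{proposition}\label{ret}
For $d\ge d_0$ and every $n\ge1$,
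\begin{equation}\label{IH}
q(n)\le n^{-100},\qquad r(n)\le n^{-150}.
\end{equation}
Moreover $\sum_n r(n)\le Cd^{-2}$ and $1-\theta\le Cd^{-3}$.
\end{proposition}

\subsection{Outline of the proof}
As in \cite{ES,EGH}, we use an induction on time, and we look for times after which the walk avoids its past. Those works find such times by showing that the past is geometrically sparse. Here we use the last-exit decomposition, familiar from the capacity of random walks. It is available because $T$ is a bijection, and it only needs the number of visited sites (Lemma \ref{fresh}).

A \emph{contact} of a path $\gamma$ is a pair $s<t$ with $\gamma_s=\gamma_t$, and its \emph{span} is $t-s$. A trail without long contacts has many steps that can be modified independently, in the spirit of Kesten's patterns \cite{K}. This spreads out its endpoint (Lemma \ref{clean}). A long closed trail either contains a long piece of this kind with adjacent endpoints, or makes two separate unlikely returns. In both cases the bound is better than \eqref{IH}, which closes the induction.

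\subsection{Short times}
Put $\kappa=10^6$ and $n_0=d^{2000}$.

\begin{lemma}\label{short}
For $n\le n_0$ we have $q(n)\le Cd^{-\lceil(n\wedge\kappa)/2\rceil}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the first time at which some site has been visited $\kappa+1$ times. For $j\le\kappa$, at most $Cd^{\lfloor j/2\rfloor}$ paths of $j$ steps have a given displacement. Indeed, an axis along which the displacement vanishes is either not used or used at least twice. On $\{t<\tau,\ L\ge t\}$, (M1) shows that each continuation of the trail by $j$ steps has conditional probability at most $d^{-j}$. So on this event
\begin{equation}\label{loc}
\bP(X_{t+j}=y,\ L\ge t+j\mid\cF_t)\le Cd^{-\lceil j/2\rceil},\qquad 1\le j\le\kappa .
\end{equation}
Taking $t=0$ proves the lemma for $n\le\kappa$.

Let $s$ be a stopping time. On $\{s<\tau,\ L\ge s\}$, the conditional probability of a return to $X_s$ by time $n_0\wedge\tau\wedge L$ is at most $C/d+Cn_0d^{-\kappa/2}\le C/d$. Here we apply \eqref{loc} at time $s$ for a return within $\kappa$ steps, and $\kappa$ steps before the return otherwise. Reaching $\tau$ takes $\kappa$ successive returns to one site. A union bound over the first visit to that site gives
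\[
\bP(\tau\le n_0\wedge L)\le n_0(C/d)^\kappa\le Cd^{-\kappa/2}.
\]
For $\kappa<n\le n_0$, combine this with \eqref{loc} at $t=n-\kappa$.
\end{proof}

For large $d$, Lemma \ref{short} gives $q(n)\le n^{-150}$ for all $n\le n_0$, since $n_0^{150}=d^{300000}$. So \eqref{IH} holds up to $n_0$.

\subsection{Fresh times}
Until the end of Section \ref{sec:step}, we fix $m>n_0$ and assume \eqref{IH} at all times smaller than $m$. Together with Lemma \ref{short}, this gives
\begin{equation}\label{sumq}
\bP(L<m)\le\sum_{\ell<m}\ell\,q(\ell)\le C/d .
\end{equation}
Let $d^{1000}\le n\le m$, and set
\[
a=\lfloor n^{0.9}\rfloor,\qquad u=4a,\qquad b=\lceil n^{0.02}\rceil .
\]
Let $B$ be the set of the first $10^4+1$ vectors of the canonical basis. Step $i$ of a nearest-neighbour path $\gamma$ is \emph{switchable} if:
\begin{itemize}
\item its increment $\gamma_i-\gamma_{i-1}$ belongs to $B$;
\item the pieces $\gamma[i-a-2,i-1]$ and $\gamma[i,i+a+1]$ are defined and are trails;
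\item these pieces have no common site, whichever element of $B$ is substituted for the $i$-th increment, the other increments being fixed.
\end{itemize}

\begin{lemma}\label{switch}
Step $2a$ of $X$ is switchable with probability at least $1/d$.
\end{lemma}

\begin{proof}
By (M2) we may consider step $a+2$ instead. Call $\eta,\eta'\in\Omega_{a+1}$ compatible if, for all $\xi\in B$, the trails $\eta$ and $\eta_{a+1}+\xi+\eta'$ have no common site. In that case \eqref{rep} shows that the concatenation of $\eta$, $\xi$ and $\eta'$ has weight at least $w(\eta)w(\eta')/(2d)$.

Let $Y,Y'$ be independent copies of $X[0,a+1]$. By \eqref{sumq}, both are trails with probability at least $1-C/d$. If they are incompatible trails, then $Y_{a+1-i}-Y_{a+1}=\xi+Y'_j$ for some $\xi\in B$ and $(i,j)\neq(0,0)$. By independence and (M2), this has probability at most
\[
|B|\sum_{\ell=1}^{a+1}(2\ell+1)q(\ell)\le C/d .
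\]
The probability in the lemma is therefore at least $|B|(1-C/d)/(2d)\ge1/d$.
\end{proof}

A time $t\ge1$ is \emph{fresh} if $X_t$ is visited for the first time, the sites $X_{t+1},\dots,X_{t+u}$ avoid $X[0,t]$, and some step in $(t+2a-b,t+2a]$ is switchable. This event belongs to $\cF_{t+u}$.

\begin{lemma}\label{fresh}
On $\{L\ge n\}$, outside an event of probability at most $\exp(-n^{0.07})$, some residue class modulo $u$ contains at least $n^{0.075}$ fresh times $t\le n-u$.
\end{lemma}

\begin{proof}
\emph{Step 1: a capacity bound.} Let $A$ be a set of at most $n$ sites, and let $e$ have its tail in $A$. Let $E(e,A)$ be the event that $X^e_1,\dots,X^e_u\notin A$ and that some step of $X^e$ in $(2a-b,2a]$ is switchable. We claim that
\begin{equation}\label{cap}
\capa(A):=\sum_{e:\ \text{tail in }A}\bP(E(e,A))\ge|A|/b .
\end{equation}

Let $G_e$ be the event that step $2a$ of $X^e$ is switchable and that $X^e_i\notin A$ for $b\le i\le b+u$. If step $2a$ is switchable, the trajectory of $e$ has length larger than $b$. Since closing is a return to $A$, the first $i\ge b$ with $X^e_i\in A$ is then at most this length. By Lemma \ref{switch} and \eqref{IH}, for each $x\in A$,
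\[
\frac1{2d}\sum_{e\text{ leaving }x}\bP(G_e)\ge\frac1d-|A|\sum_{i=b}^{b+u}q(i)\ge\frac1d-2nb^{-99}\ge\frac1{2d}.
\]
So the expected number of $e$ for which $G_e$ occurs is at least $|A|$. On $G_e$, let $j$ be the last index smaller than $b$ with $X^e_j\in A$. Then $E(T^je,A)$ occurs. As $T$ is a bijection, each edge arises as such a $T^je$ from at most $b$ edges $e$. This proves \eqref{cap}.

\emph{Step 2: summing along the trajectory.} Let $\pi_t=\bP(t\text{ is fresh}\mid\cF_t)$. If $X_t$ is a new site, (M3) gives
\[
\pi_t=\frac1{2d-1}\sum_{e\text{ leaving }X_t}\bP(E(e,A))\Big|_{A=\{X_0,\dots,X_t\}} .
\]
The edge leading back to $X_{t-1}$ contributes zero to this sum. Let $A^*=\{X_0,\dots,X_{n-u}\}$. On $\{L\ge n\}$ we have $|A^*|\ge(n-u)/d\ge n/(2d)$. The event $E(e,A)$ decreases with $A$, and each site of $A^*\setminus\{0\}$ is new exactly once. Therefore
\[
\sum_{t=1}^{n-u}\pi_t\ge\frac{\capa(A^*)-2d}{2d}\ge\frac{n}{4d^2b}-1\ge uS,\qquad S:=2n^{0.075},
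\]
where we used $d\le n^{0.001}$. So $\sum\pi_t\ge S$ over some residue class modulo $u$.

\emph{Step 3: concentration.} Fix a residue class, and let $M$ be its number of fresh times $t\le n-u$. Whether $t$ is fresh is known at time $t+u$. Conditioning successively along the class, we obtain
\[
\bE\Big[\exp\Big(-M+(1-\ee^{-1})\sum\pi_t\Big)\Big]\le1 .
\]
Hence $\bP(M\le S/2,\ \sum\pi_t\ge S)\le \ee^{-S/8}$. A union bound over the $u$ classes completes the proof.
\end{proof}

\subsection{Trails without long contacts}
A trail of length $n$ is \emph{clean} if it has no contact of span larger than $n^{0.9}$.

\begin{lemma}\label{clean}
For $d^{1000}\le n\le m$ and $y\in\Z^d$,
\[
\bP(X[0,n]\text{ is a clean trail},\ X_n=y)\le n^{-200}.
\]
\end{lemma}

\begin{proof}
Consider the walk that, at each time $t$, chooses uniformly among the edges at its position that were not used in its last $a+1$ steps. It is killed if there is no such edge. Let $Q$ be its law on paths of $n$ steps, a measure of mass at most one. Along a clean trail, this walk remembers every edge already used at its current position. So (M1) gives
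\begin{equation}\label{dom}
w(\gamma)\le Q(\gamma)\qquad\text{for every clean }\gamma\in\Omega_n .
\end{equation}

We claim that $Q(\gamma)$ does not change if the increment of a switchable step $i$ is replaced by another element of $B$. The transition probability at time $t$ depends only on $\gamma[t-a-1,t+1]$, up to translation. If this window contains step $i$, it lies within the two pieces adjacent to that step. These pieces have no common site, before or after the change. So step $i$ repeats no edge of the window, and it uses exactly one edge at each of its two ends. Apart from this edge, the edges remembered at $\gamma_t$ all belong to the piece containing $\gamma_t$, whose shape is unchanged. This proves the claim.

Fix a residue class modulo $u$, and let $I(\gamma)$ be the set of switchable steps in it. Since $u>a+2$, changing the increments in $I(\gamma)$ within $B$ does not change $I(\gamma)$. The paths are thus partitioned into families indexed by $B^{I}$, and $Q$ is constant on each family. The vectors of $B$ are linearly independent, so within a family the endpoint determines how often each of them is used. The largest multinomial probability is at most $C|I|^{-(|B|-1)/2}$. It follows that
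\[
Q\big(\gamma_n=y,\ |I(\gamma)|\ge n^{0.05}\big)\le Cn^{-250}.
\]

Each fresh time $t$ provides a switchable step $t+2a-j$ with $0\le j<b$. So $n^{0.075}$ fresh times in one class provide at least $n^{0.075}/b\ge n^{0.05}$ switchable steps in one class. By Lemma \ref{fresh} and \eqref{dom}, the probability in the statement is at most $\exp(-n^{0.07})+Cun^{-250}\le n^{-200}$.
\end{proof}

\subsection{Proof of Proposition \ref{ret}}\label{sec:step}
We prove \eqref{IH} at time $m$. The quantity $r(m)$ is the total weight $w$ of the closed trails in $\Omega_m$. Call a contact \emph{intermediate} if its span lies in $(m^{0.8},m^{0.9}]$.

\subsubsection*{Step 1: closed trails with no intermediate contact}
Take a contact $(s,t)$ of minimal span among those of span larger than $m^{0.9}$. There is one, because $(0,m)$ is a contact. The piece $\gamma[s,t-1]$ has length $n\ge m^{0.9}-1\ge d^{1000}$, and its contacts have span at most $m^{0.8}\le n^{0.9}$. So it is clean, and its endpoints are neighbours. By (M2) and Lemma \ref{clean}, these trails have total weight at most
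\[
m\sum_{n\ge m^{0.9}-1}2d\,n^{-200}\le m^{-170}.
\]

\subsubsection*{Step 2: closed trails with an intermediate contact}
Shift time cyclically so that this contact becomes $(0,\ell)$, and translate the trail to start at $0$. This map is at most $m$-to-one. It removes one passage and adds another, so by \eqref{rep} it changes $w$ by a factor at most $2d$. These trails therefore have total weight at most
\begin{equation}\label{rot}
2dm\sum_{m^{0.8}<\ell\le m^{0.9}}\bP(X_\ell=X_m=0,\ L\ge m).
\end{equation}

Apply Lemma \ref{fresh} with $n=m$. Outside its exceptional event there are two fresh times in one class, and hence a fresh time $t$ with $\ell\le u<t\le m-u$. If $X_m=0$, the walk returns to $X[0,t]$, and it first does so at a time $t+i$ with $u<i<m$. By (M3), given $\cF_t$ with $X_t$ new, such a first return has probability at most
\[
\frac{2d}{2d-1}\,m\sum_{u<i<m}q(i)\le2mu^{-99}.
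\]
The event $\{X_\ell=0,\ L\ge\ell\}$ belongs to $\cF_t$. Summing over $t$, we get
\[
\bP(X_\ell=X_m=0,\ L\ge m)\le\exp(-m^{0.07})+2m^2u^{-99}r(\ell).
\]
Now $u^{-99}\le m^{-89}$ and $\sum_{m^{0.8}<\ell<m}r(\ell)\le m^{-119}$. So \eqref{rot} is at most $Cd\,m^{-205}\le m^{-200}$.

\subsubsection*{Step 3: conclusion}
Steps 1 and 2 give $r(m)\le m^{-150}$. A trail of length $m$ is either clean or has a contact of span larger than $m^{0.9}$. By Lemma \ref{clean} and (M2),
\[
q(m)\le m^{-200}+m\sum_{m^{0.9}<\ell\le m}r(\ell)\le m^{-100}.
\]
No constant in this argument depends on $m$, so \eqref{IH} holds for all times once $d\ge d_0$.

Finally, $r(n)=0$ for $n\le3$. For $4\le n\le\kappa$, Lemma \ref{short} gives $r(n)\le Cd^{-2}$. For these $n$ we also have $\bP(L=n)\le r(n)/d$, because closing requires one more prescribed pair at the origin. By Lemma \ref{short} and \eqref{IH},
\[
\sum_{n>\kappa}r(n)\le Cn_0d^{-\kappa/2}+n_0^{-149}\le Cd^{-3}.
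\]
This proves the last two bounds of the proposition. \qed

\section{The collapse transition: proof of Theorems \ref{thA}, \ref{thB} and \ref{thC}}

\subsection{Preparations}
Since $K_1\le d$ and $\bE[K_1]=d\theta$, Proposition \ref{ret} gives
\begin{equation}\label{K1}
\bP(K_1<d)\le d(1-\theta)\le Cd^{-2}.
\end{equation}
Count the returns to $0$ of $X^e$, over all the edges $e$ that leave $0$ along an infinite trajectory. The total is $\sum_i m_i(m_i-1)$, so
\begin{equation}\label{mm}
\bE\Big[\sum_{i\le N}m_i(m_i-1)\Big]\le2d\sum_nr(n)\le C/d .
\end{equation}
If $K_1=d$ and every $m_i$ equals one, then $N=d$. By \eqref{K1} and \eqref{mm},
\begin{equation}\label{Nd}
\bP(N<d)\le C/d .
\end{equation}

We also need a consequence of Theorem \ref{thD} for the polymer measure. For every potential $g$, every $\lambda\in[0,1]$ and all $t,\varepsilon>0$,
\begin{equation}\label{LD}
P_{n,h+tg}\big(H_g\le(\cE_g(\lambda)-\varepsilon)n\big)\le \ee^{t(\cE_g(\lambda)-\varepsilon)n}\frac{Z_n(h)}{Z_n(h+tg)}\le \ee^{-t\varepsilon n+o(n)}.
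\end{equation}

\subsection{Proof of Theorem \ref{thA}}
The summand in \eqref{defh} is convex in $j$ and vanishes at $j=0$. So its ratio to $j$ is non-decreasing, and so is $h(k)/(k(k-1))$ for $k\ge2$. Comparing with $k=d$ gives $h(k)\le Ck(k-1)/d$. By \eqref{E01}, \eqref{mm} and \eqref{K1},
\begin{equation}\label{Eb}
\cE_h(0)\le Cd^{-3},\qquad \cE_h(1)\ge\frac{h(d)}{d}\,\bP(K_1=d)\ge\bar h-Cd^{-2}.
\end{equation}
The theorem follows from Theorem \ref{thD}, \eqref{der} and \eqref{hbar}. \qed

\subsection{Proof of Theorem \ref{thB}}
(1) Apply \eqref{LD} with $g=-h$, $t=1-\beta$, $\lambda=0$ and $\varepsilon=d^{-3}$. By \eqref{Eb}, we have $H_h\le Cd^{-3}n$ except with exponentially small probability. For $k\ge2$, convexity gives $h(k)\ge kh(2)/2\ge k/(2d)$. So at most $2dH_h$ monomers are not isolated.

(2) By \eqref{rep}, $P_{n,h}$ is the law of $X[0,n]$ given $L\ge n$. A monomer that is not isolated belongs to a contact. By (M2), the mean number of contacts is at most $\theta^{-1}n\sum_\ell r(\ell)\le Cd^{-2}n$. The formula for $Z_n(h)$ follows from \eqref{rep} and $\bP(n\le L<\infty)\le\sum_{\ell\ge n}\ell^{-150}$.

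(3) Let $D(k)=\bar hk-h(k)$. Apply \eqref{LD} with $g=h$, $t=\beta-1$, $\lambda=1$ and $\varepsilon=d^{-2}$. By \eqref{Eb}, we have $H_D\le Cd^{-2}n$ except with exponentially small probability. The function $D$ is concave, with $D(0)=D(d)=0$ and $D(d-1)=\log(2d-1)-\bar h\ge1$. Hence $D(k)\ge k/d$ for $k\le d-1$. So at most $dH_D$ monomers are not saturated. \qed

\subsection{Proof of Theorem \ref{thC}}
(1) On $\{0,\dots,d\}$, the function $g$ coincides with a polynomial of degree $p\in\{2,\dots,d\}$, with leading coefficient $c\neq0$. Write $K_\lambda=\sum_{i\le N}m_i\epsilon_i$, where the $\epsilon_i$ are independent Bernoulli variables of parameter $\lambda$. Expand $g(K_\lambda)$ using $\epsilon_i^2=\epsilon_i$. The coefficient of $\lambda^p$ in $\bE[g(K_\lambda)]$ is
\[
c\,p!\ \bE\Big[\sum_{i_1<\dots<i_p\le N}m_{i_1}\cdots m_{i_p}\Big],
\]
which is not zero by \eqref{Nd}. So $\cE_g$ has degree $p-1\ge1$ and is not constant. The claim follows from \eqref{der}.

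(2) Take $\lambda=j/d$. On $\{N=d\}$, the variable $K_\lambda$ is binomial with parameters $d$ and $\lambda$. Let $Y$ be binomial with parameters $d-1$ and $\lambda$. Size-biasing and \eqref{Nd} give
\[
\bE\big[K_\lambda(K_\lambda-j)^2\big]\le\lambda d\,\bE\big[(1+Y-j)^2\big]+\lambda d\cdot d^2\,\bP(N<d)\le C\lambda d^2 .
\]
So $\cE_{g_j}(\lambda)\ge-Cd$. Since $H_{g_j}(\gamma)=-\sum_{i=1}^{n-1}(k_{\gamma_i}(\gamma)-j)^2$, the claim follows from \eqref{LD} with $\varepsilon=1$. \qed

\section{Appendix: proof of Lemma \ref{coll}}
The lemma belongs to the theory of collapsible graphs \cite{Ca}. We give a direct proof.

\subsubsection*{Step 1: the cube $\{0,1\}^3$ is collapsible}
The edges of the cube split into the Hamiltonian cycle
\[
000,\ 010,\ 011,\ 111,\ 110,\ 100,\ 101,\ 001
\]
and the four chords $\{000,100\}$, $\{010,110\}$, $\{001,011\}$, $\{101,111\}$. Any two chords are joined by an edge of the cycle.

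Let $O$ be a vertex set of even size, and call an edge \emph{split} if exactly one of its ends is in $O$. The number of split chords is even. If it is zero, start from the cycle. If it is two, start from the cycle with one edge joining these two chords removed. In both cases the vertices whose degree has the wrong parity form a union of chords, and we add these chords.

By symmetry, any edge of the cube can be made a chord. So the only remaining case is that every edge is split, and we may then assume $O=\{000,011,101,110\}$. Delete from the cube the edges $\{000,100\}$, $\{000,010\}$, $\{011,001\}$ and $\{011,111\}$. What is left is connected, and its odd vertices are those of $O$.

\subsubsection*{Step 2: unions}
Let $G_1,G_2$ be collapsible graphs whose vertex sets $V_1,V_2$ intersect, and let $O\subset V_1\cup V_2$ have even size. Choose a connected spanning subgraph of $G_2$ with the required parities on $V_2\setminus V_1$, using a common vertex to make the prescribed set even. Delete its edges that have both ends in $V_1$. Each vertex of $V_2\setminus V_1$ keeps its degree and is still connected to $V_1$. The vertices with the wrong parity now form a subset of $V_1$ of even size, and a connected spanning subgraph of $G_1$ corrects them. So $G_1\cup G_2$ is collapsible.

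A junction is a union of three-dimensional unit cubes, which can be ordered so that each meets the union of the previous ones. Adding edges preserves collapsibility, so the lemma follows. \qed

\end{document}
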